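\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ht}{Ht}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}

\title[The generalized $p$-adic Littlewood conjecture]{A counterexample to the generalized $p$-adic Littlewood conjecture over the Eisenstein integers}
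\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The generalized $p$-adic Littlewood conjecture predicts that a real number and a $p$-adic number are badly approximable in the multiplicative sense only if they are roots of one quadratic polynomial. We disprove its analogue over the Eisenstein integers at a split prime $\pi$ of norm $43$. The counterexample comes from a bounded orbit of the full diagonal group on the noncompact quotient of $\PGL_2(\C)\times\PGL_2(\Q_{43})$ by $\PGL_2(\Z[\omega][1/\pi])$. The closure of this orbit contains no compact orbit. It therefore carries minimal sets and ergodic measures which are not homogeneous, contrary to the $S$-arithmetic form of the conjectures of Margulis. The construction rests on a subdivision rule for discrete conformal maps which produces only finitely many shapes of quadrilaterals.
\end{abstract}
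\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

The $p$-adic Littlewood conjecture of de Mathan and Teuli\'e \cite{dMT04} asserts that $\inf_{q\ge1}q\,|q|_p\,\|q\alpha\|=0$ for every real number $\alpha$. Einsiedler and Kleinbock \cite{EK07} related it to the diagonal action on a quotient of $\mathrm{SL}_2(\R)\times\mathrm{SL}_2(\Q_p)$, and proved that its exceptions have Hausdorff dimension zero. From that point of view the natural object is a pair $(\alpha,\beta)\in\R\times\Q_p$. The \emph{generalized $p$-adic Littlewood conjecture} (see \cite{EK07,BBEK15}) predicts that
\begin{equation}\label{eq:glc}
\inf_{(a,b)\in\Z^2\setminus\{0\}}\ \max(|a|,|b|)\,|a\alpha-b|\,|a\beta-b|_p=0,
\end{equation}
unless $\alpha$ and $\beta$ are roots of the same irreducible quadratic polynomial over $\Q$.

This prediction belongs to a family of rigidity conjectures for diagonal actions of higher rank; see Margulis \cite{Mar00}, and Einsiedler--Lindenstrauss \cite{EL06} for the $S$-arithmetic setting. For an irreducible lattice in a product of two groups of rank one, they predict that minimal sets and ergodic measures are homogeneous. For measures, results of this kind are known under a hypothesis of positive entropy \cite{Lin06,EKL06,EL15}. Nonhomogeneous orbit closures were found by Maucourant \cite{Mau10} for nonmaximal tori, and by Shapira \cite{Sha11} and Tomanov \cite{Tom13} for certain unbounded orbits of maximal tori.

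Over function fields more is known. Adiceam, Nesharim and Lunnon \cite{ANL21} showed that the generating series of the paperfolding sequence violates the $t$-adic Littlewood conjecture in characteristic $3$, and Lai and Sprang \cite{LS26} gave counterexamples in every odd characteristic. These results control the degrees of certain polynomials. They give no bound for heights of coefficients, so they do not specialize to number fields.

Here we give a counterexample to the analogue of \eqref{eq:glc} over a number field. The main tool is the theory of discrete conformal maps, that is, maps $\Z^2\to\C$ under which every unit square has cross-ratio $-1$. It is classical that such a map defines a flat connection on $\Z^2$ depending on a parameter (cf.\ Nijhoff--Capel \cite{NC95} and Bobenko--Pinkall \cite{BP96}). We introduce a subdivision rule which acts on the shapes of the quadrilaterals through the octahedral group (cf.\ Proposition~\ref{prop:subdivision}). Iterating it gives a self-similar map with finitely many shapes, whose positive horizontal axis traces the dragon curve of \cite{DK70}. For suitable values of the parameter the connection takes values in an arithmetic group (cf.\ Proposition~\ref{prop:integral}). Horizontal steps are then long at the complex place and short at the $p$-adic place, while vertical steps behave in the opposite way, so the connection follows an entire diagonal orbit (cf.\ Proposition~\ref{prop:displacement}). The description of diagonal orbits by square tilings labelled with quaternions goes back to Mozes \cite{Moz95}. We now state the results.

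Let $\omega=e^{2\pi i/3}$, $K=\Q(\omega)$ and $\cO=\Z[\omega]$. From now on $\pi$ denotes a prime element of $\cO$, and $K_\pi$ is the completion, normalized by $|\pi|_\pi=|\pi|^{-2}$. Call $\pi$ \emph{admissible} if
$$
\pi\equiv1\pmod{2\cO}\qquad\text{and}\qquad \pi^2-1\ \text{is a sum of two squares in }K.
$$
Put
$$
G=\PGL_2(\C)\times\PGL_2(K_\pi),\qquad \Gamma=\PGL_2(\cO[1/\pi]),\qquad X=\Gamma\backslash G,
$$
and let $A\subset G$ be the full diagonal group.

\begin{theorem}\label{thm:littlewood}
Let $\pi$ be admissible. There exist a transcendental number $\alpha\in\C$, a number $\beta\in K_\pi$ and a constant $c>0$ such that
\begin{equation}\label{eq:main}
\max(|a|,|b|)^2\,|a\alpha-b|^2\,|a\beta-b|_\pi\ \ge\ c
\qquad\text{for all }(a,b)\in\cO^2\setminus\{0\}.
\end{equation}
The number $\alpha$ is the image of $\prod_{j\ge0}\bigl(1-i\pi^{-2^j}\bigr)$ under a M\"obius transformation with coefficients in $K(i)$.
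\end{theorem}

The squares in \eqref{eq:main} come from the normalized absolute value of $\C$, so its left side is the exact analogue of the product in \eqref{eq:glc}.

\begin{corollary}\label{cor:43}
The prime $\pi=7+6\omega$ is admissible, and $K_\pi=\Q_{43}$. Hence the generalized $p$-adic Littlewood conjecture over $\Z[\omega]$ fails at this split prime.
\end{corollary}

Theorem~\ref{thm:littlewood} is obtained from the orbit constructed for the following statement.

\begin{theorem}\label{thm:orbit}
Let $\pi$ be admissible. There is a bounded $A$-orbit in $X$ whose closure $Y$ contains no compact $A$-orbit.
\end{theorem}

A closed $A$-invariant set is \emph{homogeneous} if it is an orbit of a closed subgroup $H\supset A$. An $A$-invariant probability measure is homogeneous if it is the $H$-invariant measure on such an orbit.

\begin{corollary}\label{cor:rigidity}
No $A$-minimal subset of $Y$ is homogeneous, and neither is any $A$-invariant probability measure on $Y$. In particular, $X$ carries a compactly supported, nonhomogeneous, $A$-ergodic probability measure.
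\end{corollary}

We do not settle \eqref{eq:glc} over $\Z$, nor the conjecture of de Mathan and Teuli\'e, which corresponds to a rational $\beta$. Remark~\ref{rem:limits} explains where the method stops.

\section{Diagonal orbits and approximation}

This section collects the standard facts about $X$ which we need. Write $\cO_S=\cO[1/\pi]$. By the product formula, $|x|^2|x|_\pi\ge1$ for nonzero $x\in\cO_S$, with equality for units. The homomorphism
$$
\ell:A\longrightarrow\R^2,\qquad
\bigl(\diag(\lambda,1),\diag(\mu,1)\bigr)\longmapsto\bigl(\log|\lambda|^2,\log|\mu|_\pi\bigr),
$$
is proper and has cocompact image.

\subsection{Bounded orbits}
For a nonzero row vector $x\in\cO_S^2$ and $g=(g_\infty,g_\pi)\in G$, set
$$
\Ht(x,g)=\frac{\|xg_\infty\|^2}{|\det g_\infty|}\cdot\frac{\|xg_\pi\|_\pi}{|\det g_\pi|_\pi^{1/2}},
$$
where both norms are maximum norms. This does not depend on the matrices chosen to represent $g$.

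\begin{lemma}\label{lem:bounded}
Suppose that $\Gamma gA$ is bounded in $X$, and fix matrices representing $g$. There is $c>0$ such that, for every nonzero $x\in\cO_S^2$, the coordinates $(l_1,l_2)=xg_\infty$ and $(m_1,m_2)=xg_\pi$ satisfy
\begin{equation}\label{eq:product}
|l_1l_2|^2\,|m_1m_2|_\pi\ge c.
\end{equation}
In particular, the points $\alpha=g_\infty(\infty)$ and $\beta=g_\pi(\infty)$ are finite and satisfy \eqref{eq:main}.
\end{lemma}

\begin{proof}
For $h$ in a fixed compact subset of $G$ one has $\Ht(x,h)\gg\|x\|^2\|x\|_\pi\ge1$. Also $\Ht(x,\gamma h)=\Ht(x\gamma,h)$ for $\gamma\in\GL_2(\cO_S)$. Hence $\Ht(x,ga)$ has a positive lower bound independent of $x$ and of $a\in A$. On the other hand,
$$
\inf_{\lambda}\frac{\max(|\lambda l_1|,|l_2|)^2}{|\lambda|}=|l_1l_2|,
\qquad
\inf_{\mu}\frac{\max(|\mu m_1|_\pi,|m_2|_\pi)}{|\mu|_\pi^{1/2}}\le|\pi|\,|m_1m_2|_\pi^{1/2}.
$$
This gives \eqref{eq:product}. Taking $x=(0,1)$ shows that $\alpha$ and $\beta$ are finite. For $x=(a,-b)\in\cO^2$, the numbers $l_1$ and $m_1$ are fixed multiples of $a\alpha-b$ and $a\beta-b$, while $|l_2|\ll\max(|a|,|b|)$ and $|m_2|_\pi\ll1$. Thus \eqref{eq:main} holds.
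\end{proof}

\subsection{Compact orbits}

\begin{lemma}\label{lem:compact}
Let $h\in G$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\Gamma hA$ is compact in $X$, then every compact subset of $G/A$ contains only finitely many of the points $\gamma hA$, $\gamma\in\Gamma$.
\item If $H\supset A$ is a closed subgroup and $\Gamma hH$ is compact in $X$, then so is $\Gamma hA$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), choose a compact set $C\subset A$ with $\Gamma hA=\Gamma hC$. Let $C'\subset G$ be compact, and suppose that $\gamma ha\in C'$. Write $ha=\gamma'hc$ with $\gamma'\in\Gamma$ and $c\in C$. Then $\gamma hA=\gamma\gamma'hA$, and $\gamma\gamma'$ lies in the finite set $\Gamma\cap C'C^{-1}h^{-1}$.

For (ii), it suffices to show that $A$ is open in $H$. Indeed, the $A$-orbits in $\Gamma hH$ are then open, hence closed. Suppose that $A$ is not open in $H$. Then $H$ contains a sequence of nontrivial elements $u_n^-u_n^+$, with $u_n^-$ lower unipotent, $u_n^+$ upper unipotent and $u_n^\pm\to1$. Each has four off-diagonal coordinates, two at each place. After passing to a subsequence, one fixed coordinate is nonzero for all $n$. Conjugate by diagonal matrices at the corresponding place so that this coordinate becomes $1$. The other three coordinates still tend to $0$. In the limit we obtain a nontrivial element of $H$ in one of the four root groups. Conjugating it by $A$ shows that $H$ contains the whole root group.

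Fix $x\ne0$. There is an element $u$ of this root group for which one of the four coordinates of $xhu$ vanishes. Since $\Gamma huA$ is bounded, this contradicts \eqref{eq:product}.
\end{proof}

\section{Subdivision of discrete conformal maps}

\subsection{Nets}
Let $L=K(i)=\Q(i,\sqrt3)\subset\C$, with ring of integers $\cO_L$. The nontrivial automorphism $\sigma$ of $L/K$ changes the signs of $i$ and $\sqrt3$. Set
$$
x_0=\frac{(1+i)(1+\sqrt3)}2,\qquad
\Omega=\{i^kx_0,\ i^kx_0^{-1}:0\le k\le3\}.
$$
On the Riemann sphere, $\Omega$ is the vertex set of a cube. Since $|x_0|\ne1$, it contains none of $\pm1,\pm i$.

\begin{lemma}\label{lem:omega}
Every $x\in\Omega$ is a unit of $\cO_L$ with $xx^\sigma=-1$. The set $\Omega$ is stable under
$$
x\longmapsto ix,\qquad x\longmapsto\frac1x,\qquad x\longmapsto\varphi(x):=\frac{1-x}{1+x}.
$$
\end{lemma}

\begin{proof}
One has $x_0^2-(1+i)x_0-i=0$, $x_0x_0^\sigma=-1$ and $ii^\sigma=1$. This proves the first assertion. The quadratic equation also gives $\varphi(x_0)=-i/x_0$ and $\varphi(ix_0)=-x_0$. Stability under $\varphi$ follows, because $\varphi(-x)=1/\varphi(x)$ and $\varphi(1/x)=-\varphi(x)$. The other two maps preserve $\Omega$ by definition.
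\end{proof}

Throughout, $e$ and $e'$ denote perpendicular elements of $\{\pm e_1,\pm e_2\}\subset\Z^2$. A vertex $(m,n)$ is \emph{even} if $m+n$ is even. Let $I,J\subset\Z$ be intervals with at least two elements, and let $z:I\times J\to L$ be a map. At a corner $v$ of a unit square $\{v,v+e,v+e',v+e+e'\}$, write
$$
a=z(v+e)-z(v),\qquad b=z(v+e')-z(v).
$$
We call $z$ a \emph{net} if, at every corner of every unit square,
\begin{equation}\label{eq:net}
a\neq0,\qquad \frac ba\in\Omega,\qquad z(v+e+e')=z(v)+\frac{2ab}{a+b}.
\end{equation}
The sides opposite to $a$ and $b$ are then
\begin{equation}\label{eq:opposite}
\begin{aligned}
a^*&:=z(v+e+e')-z(v+e')=b\,\frac{a-b}{a+b},\\
b^*&:=z(v+e+e')-z(v+e)=a\,\frac{b-a}{a+b}.
\end{aligned}
\end{equation}
Thus $aa^*=-bb^*$, which is the cross-ratio equation. A net is \emph{reduced} if $z(v+e)\ne z(v-e)$ whenever both values are defined.

\begin{lemma}\label{lem:corner}
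\begin{enumerate}[label=\textup{(\roman*)}]
\item If \eqref{eq:net} holds at one corner of a unit square, then it holds at all four.
\item If a net satisfies $z(v+e)=z(v-e)$, then $z(v+e'+e)=z(v+e'-e)$ whenever these values are defined.
\end{enumerate}
\end{lemma}

\begin{proof}
At the corner $v+e$ the two differences are $-a$ and $b^*$. Their ratio is $-b^*/a=\varphi(b/a)\in\Omega$, and
$$
\frac{2(-a)b^*}{-a+b^*}=b-a=z(v+e')-z(v+e).
$$
Hence \eqref{eq:net} holds at $v+e$. Since \eqref{eq:net} is symmetric in $a$ and $b$, this proves (i). For (ii), the two squares in question have the same differences $a,b$ at $v$.
\end{proof}

\subsection{The subdivision rule}
Put $\eta=(1-i)/2$. Attach to each directed edge the weight
$$
\eta(v,e)=
\begin{cases}
\eta,&\text{if $v$ is even and $e$ is horizontal, or $v$ is odd and $e$ is vertical},\\
\bar\eta,&\text{otherwise}.
\end{cases}
$$
For a net $z$, define a map $Sz$ on the rectangle of twice the size by
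\begin{equation}\label{eq:subdivision}
\begin{aligned}
Sz(2v)&=z(v),\\
Sz(2v+e)&=z(v)+\eta(v,e)\,a,\\
Sz(2v+e+e')&=z(v)+\frac{ab}{\eta(v,e)\,a+\eta(v,e')\,b}.
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:subdivision}
The map $Sz$ is well defined and is a net. If $z$ is reduced, then so is $Sz$.
\end{proposition}

\begin{proof}
Write $\nu=\eta(v,e)$, so that $\eta(v,e')=\bar\nu$. Then
$$
\nu+\bar\nu=1,\qquad \nu\bar\nu=\tfrac12,\qquad
\epsilon:=\bar\nu/\nu=\bar\nu-\nu\in\{\pm i\}.
$$
The denominator in \eqref{eq:subdivision} is nonzero, because $b/a\neq\pm i$. The value at the midpoint of an edge is the same when computed from either end, because $\eta(v+e,-e)=1-\nu$.

Now consider the centre of a square. At the corner $v+e$, the differences $-a$ and $b^*$ have weights $\bar\nu$ and $\nu$. The value computed from this corner, minus $z(v)$, is
$$
a+\frac{-ab^*}{-\bar\nu a+\nu b^*}
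=a+\frac{a(b-a)}{a+\epsilon b}
=\frac{(1+\epsilon)ab}{a+\epsilon b}
=\frac{ab}{\nu a+\bar\nu b}.
$$
Any two adjacent corners therefore give the same value, and $Sz$ is well defined.

Every unit square of the new rectangle has a corner of the form $2v$. The differences of $Sz$ there are $\nu a$ and $\bar\nu b$. Their ratio $\epsilon b/a$ lies in $\Omega$, and
$$
\frac{2(\nu a)(\bar\nu b)}{\nu a+\bar\nu b}=\frac{ab}{\nu a+\bar\nu b}.
$$
By Lemma~\ref{lem:corner}(i), $Sz$ is a net.

Finally, suppose that $Sz(w+e)=Sz(w-e)$. By Lemma~\ref{lem:corner}(ii), we may assume that the coordinate of $w$ perpendicular to $e$ is even. If $w=2v+e$, then $z(v+e)=z(v)$, which is impossible. If $w=2v$, then $z(v+e)=z(v-e)$, because $\eta(v,e)=\eta(v,-e)$. In that case $z$ is not reduced.
\end{proof}

\subsection{The dragon net}
Let $z_0$ be the net on $\{-1,0,1\}^2$ determined by
$$
z_0(0)=0,\qquad z_0(\pm e_1)=\pm1,\qquad z_0(\pm e_2)=\pm x_0.
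$$
It is reduced. Since $\eta^4=\bar\eta^4=-1/4$, the net $-4S^4z_0$ agrees with $z_0$ at these five points, hence on $\{-1,0,1\}^2$. The operator $S$ commutes with scaling and with restriction. Consequently each of the nets $(-4)^nS^{4n}z_0$ extends the preceding one. Their union is a reduced net
$$
z:\Z^2\longrightarrow L\qquad\text{with}\qquad z=-4S^4z.
$$
For the rest of the paper $z$ denotes this net. Its horizontal edges and its \emph{turns} are
$$
h_v=z(v+e_1)-z(v),\qquad \rho(v)=h_v/h_{v-e_1}.
$$
Any two consecutive edges along a horizontal or vertical line share a perpendicular edge. Since $z$ is reduced, their ratio lies in the finite set
$$
\cR=\{xx':x,x'\in\Omega\}\setminus\{-1\}.
$$

\begin{lemma}\label{lem:dragon}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $0\le j<k$, and let $n$ be divisible by $2^{k+1}$. Then $\rho\bigl(2^j(2l+1),n\bigr)=(-1)^l\,i$ for all $l\in\Z$.
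\item For $k\ge2$, every square of side $2^{k+2}$ in $\Z^2$ contains $2^{k-1}$ even vertices $v$ whose words $\bigl(\rho(v+je_1)\bigr)_{1\le j\le2^k}$ are pairwise distinct.
\item The numbers $d_m=h_{(m,0)}$, $m\ge0$, satisfy $d_0=1$ and
$$
(d_{2m},d_{2m+1})=
\begin{cases}
(d_m,\,id_m),&m\text{ even},\\
(id_m,\,d_m),&m\text{ odd}.
\end{cases}
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:subdivision}, the turns of any net $z'$ and of its subdivision are related by
\begin{equation}\label{eq:turns}
\rho_{Sz'}(2m,2n)=\rho_{z'}(m,n),\qquad
\rho_{Sz'}(2m+1,2n)=(-1)^{m+n}\,i.
\end{equation}
The net $z$ is a $k$-fold subdivision for every $k$. Applying the first formula $j$ times and then the second proves (i).

For (ii), choose in the square a row $n$ divisible by $2^{k+1}$, and $2^{k-1}$ consecutive even abscissas on it. Let $m<m'$ be two of them. Then $m'-m$ is an odd multiple of $2^j$ for some $1\le j<k$. Choose $q\in\{1,\dots,2^j\}$ such that $m+q$ is an odd multiple of $2^{j-1}$. By (i), $\rho(m'+q,n)=-\rho(m+q,n)$.

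For (iii), part (i) and \eqref{eq:turns} show that $z$ and $Sz$ have the same turns along the positive horizontal axis. Hence $Sz(m,0)=\eta\,z(m,0)$ for $m\ge0$. The recursion now follows from \eqref{eq:subdivision} and $\bar\eta/\eta=i$.
\end{proof}

\section{The flat connection and its integrality}

For $u\ne1$ and $a\neq0$, put
$$
M_u(a)=\begin{pmatrix}1&a\\ u/a&1\end{pmatrix},
\qquad \det M_u(a)=1-u.
$$
We shall repeatedly use the product
\begin{equation}\label{eq:MM}
M_u(a)\,M_{u'}(b)=
\begin{pmatrix}
1+u'a/b&a+b\\
u/a+u'/b&1+ub/a
\end{pmatrix}.
\end{equation}
Fix an admissible prime $\pi$ and an integer $N\ge0$, to be taken large. Set
\begin{equation}\label{eq:parameter}
y=\pi^{2^N},\qquad r=\frac{y-1}2,\qquad s=\frac{y+1}2,\qquad u=\frac rs.
\end{equation}
Then $r,s\in\cO$, and $1-u=1/s$, $1+u=y/s$. To each directed edge attach the matrix
$$
T(v,v+e)=
\begin{cases}
M_{u}\bigl(z(v+e)-z(v)\bigr),&e\text{ horizontal},\\
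M_{-u}\bigl(z(v+e)-z(v)\bigr),&e\text{ vertical}.
\end{cases}
$$
The next lemma is the usual Lax representation of the cross-ratio equation (cf.\ \cite{NC95,BP96}).

\begin{lemma}\label{lem:flat}
In $\PGL_2(L)$, the product of the matrices $T$ along a path in $\Z^2$ depends only on the endpoints of the path.
\end{lemma}

\begin{proof}
By \eqref{eq:MM}, $M_{\pm u}(a)M_{\pm u}(-a)$ is scalar. Formula \eqref{eq:opposite} gives
$$
\frac{a^*}b=-\frac{b^*}a,\qquad a+b^*=b+a^*,\qquad
\frac1{a^*}+\frac1{b^*}=\frac1a+\frac1b.
$$
By \eqref{eq:MM}, these identities say that $M_u(a)M_{-u}(b^*)=M_{-u}(b)M_u(a^*)$. So the product around each unit square is trivial.
\end{proof}

For any path $0=v_0,v_1,\dots,v_n=v$, define the \emph{frame}
$$
F(v)=T(v_0,v_1)\cdots T(v_{n-1},v_n)\,\diag(h_v,1)\in\PGL_2(L).
$$
Note that $F(0)=1$. If $v$ and $v'$ are adjacent and $a=z(v')-z(v)$, then
\begin{equation}\label{eq:transition}
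F(v)^{-1}F(v')=M_{\pm u}(a/h_v)\,\diag(h_{v'}/h_v,1).
\end{equation}
The ratios $a/h_v$ and $h_{v'}/h_v$ are products of at most two elements of $\Omega$. In particular, only finitely many matrices occur in \eqref{eq:transition}.

\begin{proposition}\label{prop:integral}
There exist $B\in\GL_2(L)$ and a subgroup $\Gamma_1\subset\PGL_2(K)$, with $[\Gamma_1:\Gamma_1\cap\Gamma]<\infty$, such that
$$
\gamma(v):=BF(v)B^{-1}\in\Gamma_1\qquad\text{for every even vertex }v.
$$
\end{proposition}

\begin{proof}
\textbf{Step 1: rationality.}
We have $h_0=1$, and the ratio of two perpendicular edges with a common vertex lies in $\Omega$. By Lemma~\ref{lem:omega}, every edge $a$ of $z$ is a unit of $\cO_L$, with $aa^\sigma=1$ if it is horizontal and $aa^\sigma=-1$ if it is vertical. All the matrices $T$ therefore belong to the quaternion algebra
$$
D=\left\{\begin{pmatrix}x&w\\ uw^\sigma&x^\sigma\end{pmatrix}:x,w\in L\right\}.
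$$
By Hilbert's Theorem 90, $h_v=x/x^\sigma$ for some $x\in L^\times$. Hence $\diag(h_v,1)$ is proportional to an element of $D$, and so is $F(v)$.

\medskip\noindent
\textbf{Step 2: splitting.}
We claim that $u$ is a norm from $L$. For $N=0$ one has $u=(\pi^2-1)/(\pi+1)^2$, which is a norm by admissibility. Increasing $N$ by one replaces $u$ by $2u/(1+u^2)$, and both $2$ and $1+u^2$ are norms. This proves the claim. Write $u=\theta\theta^\sigma$ and put
$$
B=\begin{pmatrix}1&i\\1&-i\end{pmatrix}^{-1}\begin{pmatrix}\theta&0\\0&1\end{pmatrix}.
$$
Conjugation by $B$ sends the displayed element of $D$ to the matrix, in the basis $1,i$, of the $K$-linear map $l\mapsto xl+\theta wl^\sigma$ of $L$. Thus $BDB^{-1}=\Mat_2(K)$.

\medskip\noindent
\textbf{Step 3: integrality.}
Multiply the product of two consecutive matrices $T$ by $s$. By \eqref{eq:MM}, the result has entries in $\cO_L$. Its determinant is a product of two factors equal to $s-r=1$ or $s+r=y$. Hence, for $v$ even, $F(v)$ is represented by a matrix in $\GL_2(\cO_L[1/\pi])$. It follows that $\gamma(v)$ normalizes the $\cO_S$-order
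$$
\mathfrak M=\Mat_2(K)\cap B\Mat_2(\cO_L[1/\pi])B^{-1}.
$$
Let $\Gamma_1$ be the normalizer of $\mathfrak M$ in $\PGL_2(K)$. It permutes the maximal orders containing $\mathfrak M$. These are finite in number, since they lie between $\mathfrak M$ and its dual for the trace form. As $\cO_S$ is a principal ideal domain, every maximal order is conjugate to $\Mat_2(\cO_S)$, whose normalizer is $\Gamma$. After multiplying $B$ on the left by an element of $\GL_2(K)$, we may assume that $\mathfrak M\subset\Mat_2(\cO_S)$. Then $\Gamma_1\cap\Gamma$ has finite index in $\Gamma_1$.
\end{proof}

\section{Endpoints at the two places}

The two places can be treated together. Fix a $K$-embedding of $L$ into $K_\pi(i)$, and let $(E,\tau,e)$ be one of the triples
$$
(\C,\ u,\ e_1),\qquad (K_\pi(i),\ -u,\ e_2).
$$
In this section $|\cdot|$ is the absolute value of $E$, except in the expression $|y|$, which is always the complex modulus. Edges parallel to $e$ carry matrices $M_\tau$, and the other edges carry matrices $M_{-\tau}$. By \eqref{eq:parameter}, $\tau\to1$ in $E$ as $N\to\infty$. We assume that $N$ is large. All implied constants are independent of $N$ and of the vertices.

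\subsection{Construction of the endpoints}
The matrix $M_\tau(a)$ acts on $\PP^1(E)$ by $w\mapsto a\,f_\tau(w/a)$, where $f_\tau(x)=(1+x)/(1+\tau x)$. One has
\begin{equation}\label{eq:contract}
f_\tau(x)-1=\frac{(1-\tau)x}{1+\tau x},\qquad
f_\tau(x)-f_\tau(x')=\frac{(1-\tau)(x-x')}{(1+\tau x)(1+\tau x')}.
\end{equation}
Fix a closed disc $\Delta\subset E^\times$ centred at $1$, so small that the discs $\rho\Delta$, $\rho\in\cR\cup\{-1\}$, are pairwise disjoint.

\begin{lemma}\label{lem:coding}
For every sequence $(\rho_j)_{j\ge1}$ in $\cR$, there is a unique sequence $(w_j)_{j\ge0}$ in $\Delta$ with $w_{j-1}=f_\tau(\rho_jw_j)$ for all $j\geq1$. The map
$$
\kappa:(\rho_j)_{j\geq1}\longmapsto w_0
$$
is continuous and injective, and $\kappa=1+O(|1-\tau|)$.
\end{lemma}

\begin{proof}
For large $N$, the quantity $|1+\tau x|$ is bounded below on the discs $\rho\Delta$, $\rho\in\cR$. By \eqref{eq:contract}, the maps $w\mapsto f_\tau(\rho w)$ are then contractions of $\Delta$ into a disc of radius $O(|1-\tau|)$ about $1$. They are injective and have disjoint images, since $f_\tau$ is injective. All the assertions follow.
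\end{proof}

Let $v\in\Z^2$. For either choice of sign, let $a_j=z(v\pm(j+1)e)-z(v\pm je)$ be the edges of the ray from $v$ in the direction $\pm e$, and set
$$
\xi^\pm(v)=a_0\,\kappa\bigl(a_1/a_0,\ a_2/a_1,\ \dots\bigr).
$$

\begin{lemma}\label{lem:parallel}
For all adjacent vertices $v$ and $v'$, one has $\xi^\pm(v)=T(v,v')\,\xi^\pm(v')$.
\end{lemma}

\begin{proof}
We treat $\xi^+$; for $\xi^-$, replace $e$ by $-e$. If $v'-v=\pm e$, the assertion is the recursion defining $\kappa$.

Let $v'=v+e'$ with $e'$ perpendicular to $e$. Put $v_j=v+je$ and
$$
\tilde\xi_j=T(v_j,v_j+e')\,\xi^+(v_j+e').
$$
By Lemma~\ref{lem:flat} and the first case, $\tilde\xi_{j-1}=T(v_{j-1},v_j)\,\tilde\xi_j$. Thus the numbers $\tilde\xi_j/a_j$ satisfy the recursion of Lemma~\ref{lem:coding}. By uniqueness, it remains to show that they lie in $\Delta$.

Let $b_j=z(v_j+e')-z(v_j)$ and $x=b_j/a_j\in\Omega$. By \eqref{eq:opposite}, $\xi^+(v_j+e')=b_j\varphi(x)w$ with $w=1+O(|1-\tau|)$. Therefore
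$$
\tilde\xi_j/a_j=x\,f_{-\tau}\bigl(\varphi(x)w\bigr).
$$
Since $f_{-1}(\varphi(x))=1/x$ and $\Omega$ is finite, the right side is $1+O(|1-\tau|)$. It lies in $\Delta$ for large $N$.
\end{proof}

\subsection{Displacement along the diagonal group}
Define
$$
P(v)=\begin{pmatrix}\xi^+(v)/h_v&\xi^-(v)/h_v\\1&1\end{pmatrix}.
$$
Up to $O(|1-\tau|)$, the entries of the first row are $(z(v\pm e)-z(v))/h_v$. These belong to a fixed finite set, and they are distinct because $z$ is reduced. Hence all the $P(v)$ lie in a compact subset of $\GL_2(E)$ which does not depend on $N$. By Lemma~\ref{lem:parallel}, $F(v)P(v)$ sends $\infty$ and $0$ to $\xi^+(0)$ and $\xi^-(0)$. So there is $\lambda(v)\in E^\times$ with
\begin{equation}\label{eq:diagonal}
F(v)P(v)=P(0)\diag(\lambda(v),1)\qquad\text{in }\PGL_2(E).
\end{equation}
We write $P_\infty,\lambda_\infty$ and $P_\pi,\lambda_\pi$ for these objects at the two places, and put
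$$
\psi(v)=\bigl(\log|\lambda_\infty(v)|^2,\ \log|\lambda_\pi(v)|_\pi\bigr),
\qquad \Lambda=\log|y|^2.
$$

\begin{proposition}\label{prop:displacement}
One has
$$
\psi(v+e_1)-\psi(v)=(\Lambda,0)+O(1),\qquad
\psi(v+e_2)-\psi(v)=(0,\Lambda)+O(1).
$$
For large $N$, every point of $\R^2$ is within $\ell^1$-distance $4\Lambda$ of $\psi(v)$ for some even vertex $v$.
\end{proposition}

\begin{proof}
Let $v,v'$ be adjacent, and let $Q$ be the matrix on the right of \eqref{eq:transition}. By \eqref{eq:diagonal},
$$
P(v)^{-1}QP(v')=\diag(\mu^+,\mu^-),\qquad \lambda(v')/\lambda(v)=\mu^+/\mu^-.
$$
If $v'-v$ is perpendicular to $e$, then $Q$ has bounded entries and $|\det Q|\asymp|1+\tau|\asymp1$. Hence $|\mu^+/\mu^-|\asymp1$.

Let $v'=v+e$, and put $a=z(v')-z(v)$. The lower left entry of $QP(v')$ is
$$
\mu^+=1+\tau\,\xi^+(v')/a.
$$
Since $\xi^+(v')/a$ lies in one of the discs $\rho\Delta$ with $\rho\in\cR$, we get $|\mu^+|\asymp1$. Taking determinants gives $|\mu^-|\asymp|1-\tau|$. Now $|1-u|^2\asymp|y|^{-2}$ in $\C$, and $|1+u|_\pi=|y|^{-2}$. This proves the two estimates.

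Let $C$ bound the $\ell^1$-norms of the error terms, and take $N$ so large that $\Lambda>C+1$. Let $\vartheta\in\R^2$. If the $j$-th coordinate of $\vartheta-\psi(v)$ has absolute value at least $\Lambda$, then one of the steps $\pm e_j$ decreases $\|\vartheta-\psi(v)\|_1$ by at least $\Lambda-C>1$. After finitely many steps this distance is less than $2\Lambda$. At most one further step leads to an even vertex.
\end{proof}

\subsection{The complex endpoint}
Let
$$
\Theta(t)=\prod_{j\ge0}\bigl(1-it^{2^j}\bigr),\qquad |t|<1.
$$
This is a generalized Thue--Morse function; such products were studied in connection with the $t$-adic Littlewood conjecture in \cite{Bad20}.

\begin{proposition}\label{prop:product}
At the complex place,
$$
\xi^+(0)=\frac1{(1-y^{-1})\,\Theta(y^{-1})}.
$$
This number is transcendental.
\end{proposition}

\begin{proof}
Put $W_n(u)=M_u(d_0)\cdots M_u(d_{n-1})$. Since $M_u(d)$ sends $0$ to $d$, the contraction in Lemma~\ref{lem:coding} shows that $W_n(u)(0)\to\xi^+(0)$. With $U=2u/(1+u^2)$, formula \eqref{eq:MM} gives
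\begin{equation}\label{eq:doubling}
\begin{aligned}
M_u(d)M_u(id)&=\diag(1,1+iu)\,M_U\bigl((1+i)d\bigr)\diag(1-iu,1),\\
M_u(id)M_u(d)&=\diag(1,1-iu)\,M_U\bigl((1+i)d\bigr)\diag(1+iu,1).
\end{aligned}
\end{equation}
By Lemma~\ref{lem:dragon}(iii), these two types of product alternate in $W_{2n}(u)$. The diagonal matrices between consecutive ones multiply to scalars. As diagonal matrices fix the point $0$, we obtain
$$
W_{2n}(u)(0)=\frac{1+i}{1+iu}\,W_n(U)(0).
$$
If $u=(1-t)/(1+t)$, then $U=(1-t^2)/(1+t^2)$ and $(1+i)/(1+iu)=(1+t)/(1-it)$. Take $t=y^{-1}$ and iterate, using $W_1(\cdot)(0)=1$. This gives
$$
\xi^+(0)=\prod_{j\ge0}\frac{1+t^{2^j}}{1-it^{2^j}}=\frac1{(1-t)\Theta(t)}.
$$

We have $\Theta(t)=(1-it)\Theta(t^2)$. If $\Theta$ were rational, its orders at $-i$ and $i$ would differ by one. One of them would be nonzero, and $\Theta$ would have that same order at all iterated square roots of the corresponding point. This is impossible. The Taylor coefficients of $\Theta$ are powers of $i$. By Szeg\H{o}'s theorem \cite{Sze22}, a power series with finitely many distinct coefficients is rational or has the unit circle as a natural boundary. Hence $\Theta$ is transcendental over $\C(t)$.

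Finally we use Mahler's theorem \cite{Mah29}, \cite[Chapter~1]{Nis96}. It states the following. Let $f$ be a transcendental power series over a number field which converges in the unit disc and satisfies $f(t^2)=q(t)f(t)$, with $q$ a rational function over that field. Then $f(t_0)$ is transcendental for every algebraic $t_0$ with $0<|t_0|<1$ such that no $t_0^{2^j}$ is a zero or a pole of $q$. This applies to $f=\Theta$ and $t_0=y^{-1}$.
\end{proof}

\begin{remark}
The substitution \eqref{eq:doubling} replaces a matrix by a short word while raising the parameter $t$ to a power. The same device underlies nested composite pulses and Grover's fixed-point search \cite{Gro05}. Proposition~\ref{prop:subdivision} carries it out in two directions at once.
\end{remark}

\section{Proof of the main results}

Fix $N$ large enough for the preceding section, and let $B$, $\Gamma_1$ and $\gamma(v)$ be as in Proposition~\ref{prop:integral}.

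\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
\textbf{Step 1: the base point.}
At each place, \eqref{eq:diagonal} reads
\begin{equation}\label{eq:gamma}
\gamma(v)=BP(0)\,\diag(\lambda(v),1)\,\bigl(BP(v)\bigr)^{-1}.
\end{equation}
We claim that the columns of $BP_\pi(0)$ span lines defined over $K_\pi$. Take $v=2ne_2$ with $n\to+\infty$. By Proposition~\ref{prop:displacement}, $|\lambda_\pi(v)|_\pi\to\infty$. Represent $\gamma(v)$ by a matrix over $K_\pi$ of norm one, and pass to a convergent subsequence. Since $P_\pi(v)$ stays in a compact set, \eqref{eq:gamma} shows that the limit has rank one, with image spanned by the first column of $BP_\pi(0)$. Letting $n\to-\infty$ treats the second column. This proves the claim.

We may therefore choose $c_0\in K_\pi(i)^\times$ such that
$$
g:=\bigl(BP_\infty(0),\ BP_\pi(0)\diag(c_0,1)\bigr)
$$
belongs to $G$. For every even $v$, formula \eqref{eq:gamma} gives
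\begin{equation}\label{eq:reduction}
\gamma(v)^{-1}g=\Bigl(BP_\infty(v)\diag\bigl(\lambda_\infty(v)^{-1},1\bigr),\
BP_\pi(v)\diag\bigl(c_0\lambda_\pi(v)^{-1},1\bigr)\Bigr).
\end{equation}

\medskip\noindent
\textbf{Step 2: boundedness.}
The group $G$ is closed in $\PGL_2(\C)\times\PGL_2(K_\pi(i))$. By \eqref{eq:reduction}, there is a compact set $\mathcal K\subset G$ such that
\begin{equation}\label{eq:K}
\gamma(v)^{-1}ga\in\mathcal K
\qquad\text{whenever $v$ is even, $a\in A$ and }\|\ell(a)-\psi(v)\|_1\le4\Lambda.
\end{equation}
By Proposition~\ref{prop:displacement}, such a $v$ exists for every $a$. Hence $gA\subset\Gamma_1\mathcal K$. Since $\Gamma_1$ is contained in finitely many cosets $\Gamma\delta$ with $\delta\in\Gamma_1$, the orbit $\Gamma gA$ is bounded. Let $Y$ be its closure.

Conversely, for every even $v$ there is an $a$ as in \eqref{eq:K}. So all the points $\gamma(v)^{-1}gA$ lie in the compact image $\mathcal C$ of $\mathcal K$ in $G/A$.

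\medskip\noindent
\textbf{Step 3: a compact orbit would give finitely many limits.}
Suppose that $\Gamma ga_n$ converges to a point whose $A$-orbit is compact. Choose even vertices $v_n$ with $k_n:=\gamma(v_n)^{-1}ga_n\in\mathcal K$. After passing to a subsequence, $k_n\to h$ and all the $\gamma(v_n)$ lie in one coset $\Gamma\delta$, with $\delta\in\Gamma_1$. Then $\Gamma\delta hA$ is compact. The $\Gamma_1$-orbit of $hA$ in $G/A$ is covered by finitely many translates of the $\Gamma$-orbit of $\delta hA$. By Lemma~\ref{lem:compact}(i), it meets $\mathcal C$ in a finite set $\Phi$.

Let $w$ be an even vertex. We have
$$
\gamma(v_n+w)^{-1}gA=\bigl(\gamma(v_n+w)^{-1}\gamma(v_n)\bigr)\,k_nA.
$$
By \eqref{eq:transition}, the factor in parentheses belongs to a finite subset of $\Gamma_1$ depending only on $w$. Thus every limit point of the sequence $\gamma(v_n+w)^{-1}gA$ lies in $\Phi$.

\medskip\noindent
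\textbf{Step 4: the contradiction.}
Choose $k\ge2$ with $2^{k-1}>\#\Phi$, and apply Lemma~\ref{lem:dragon}(ii) to the squares $v_n+[0,2^{k+2}]^2$. After passing to a further subsequence, we obtain $2^{k-1}$ even vertices $w$ for which the words
$$
\bigl(\rho(v_n+w+je_1)\bigr)_{1\le j\le2^k}
$$
are independent of $n$ and pairwise distinct.

Consider the continuous map $G/A\to\PP^1(\C)$ given by $g'A\mapsto B^{-1}g'_\infty(\infty)$. By \eqref{eq:reduction}, it sends $\gamma(v)^{-1}gA$ to
$$
\xi^+(v)/h_v=\kappa\bigl(\rho(v+e_1),\rho(v+2e_1),\dots\bigr).
$$
By Lemma~\ref{lem:coding}, $\kappa$ maps the sets of sequences with distinct initial words of length $2^k$ to disjoint compact sets. Our $2^{k-1}$ vertices $w$ therefore give $2^{k-1}$ distinct limit points. All of them lie in $\Phi$, a contradiction. Hence $Y$ contains no compact orbit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigidity}]
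A homogeneous closed subset of $Y$ is a compact orbit of a closed group $H\supset A$. By Lemma~\ref{lem:compact}(ii), it would contain a compact $A$-orbit, contrary to Theorem~\ref{thm:orbit}. This applies to minimal sets and to supports of homogeneous measures. Since $Y$ is compact and $A$ is abelian, $Y$ carries an $A$-invariant ergodic probability measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:littlewood}]
Apply Lemma~\ref{lem:bounded} to the point $g$ constructed above. It gives \eqref{eq:main} with $\alpha=g_\infty(\infty)=B(\xi^+(0))$ and $\beta=g_\pi(\infty)$. The products $\Theta(y^{-1})$ and $\Theta(\pi^{-1})$ differ by finitely many factors in $L^\times$, and $B$ has entries in $L$. The remaining assertions follow from Proposition~\ref{prop:product}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:43}]
The norm of $\pi=7+6\omega$ is $49-42+36=43$. So $\pi$ is a split prime and $K_\pi=\Q_{43}$. For $w=2+\omega$ one has $w^2=3+3\omega$, hence $\pi=2w^2+1$. Therefore $\pi\equiv1\pmod{2\cO}$ and
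$$
\pi^2-1=(2w^2)^2+(2w)^2.
$$
Thus $\pi$ is admissible, and Theorem~\ref{thm:littlewood} applies. The same computation works for every prime of the form $2w^2+1$ with $w\in\cO$.
\end{proof}

\begin{remark}\label{rem:limits}
The subdivision rule forces the set of shapes to be stable under the octahedral group. The arithmetic then requires two further properties of the shapes. They must be units, so that the frames have bounded denominators. They must also have norm $-1$ from $K(i)$ to $K$, so that the horizontal and the vertical matrices lie in the same quaternion algebra. The second condition cannot hold if $K$ has a real embedding. For this reason the construction gives no counterexample to \eqref{eq:glc} over $\Z$.
\end{remark}

\begin{thebibliography}{BBEK15}

\bibitem[ANL21]{ANL21} F.~Adiceam, E.~Nesharim and F.~Lunnon, \emph{On the $t$-adic Littlewood conjecture}, Duke Math. J. \textbf{170} (2021), 2371--2419.

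\bibitem[Bad20]{Bad20} D.~Badziahin, \emph{On $t$-adic Littlewood conjecture for generalised Thue--Morse functions}, arXiv:2001.01422.

\bibitem[BBEK15]{BBEK15} D.~Badziahin, Y.~Bugeaud, M.~Einsiedler and D.~Kleinbock, \emph{On the complexity of a putative counterexample to the $p$-adic Littlewood conjecture}, Compos. Math. \textbf{151} (2015), 1647--1662.

\bibitem[BP96]{BP96} A.~Bobenko and U.~Pinkall, \emph{Discrete isothermic surfaces}, J. Reine Angew. Math. \textbf{475} (1996), 187--208.

\bibitem[DK70]{DK70} C.~Davis and D.~E. Knuth, \emph{Number representations and dragon curves}, J. Recreational Math. \textbf{3} (1970), 66--81 and 133--149.

\bibitem[dMT04]{dMT04} B.~de Mathan and O.~Teuli\'e, \emph{Probl\`emes diophantiens simultan\'es}, Monatsh. Math. \textbf{143} (2004), 229--245.

\bibitem[EKL06]{EKL06} M.~Einsiedler, A.~Katok and E.~Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. \textbf{164} (2006), 513--560.

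\bibitem[EK07]{EK07} M.~Einsiedler and D.~Kleinbock, \emph{Measure rigidity and $p$-adic Littlewood-type problems}, Compos. Math. \textbf{143} (2007), 689--702.

\bibitem[EL06]{EL06} M.~Einsiedler and E.~Lindenstrauss, \emph{Diagonalizable flows on locally homogeneous spaces and number theory}, International Congress of Mathematicians, Vol.~II, Eur. Math. Soc., 2006, 1731--1759.

\bibitem[EL15]{EL15} M.~Einsiedler and E.~Lindenstrauss, \emph{On measures invariant under tori on quotients of semisimple groups}, Ann. of Math. \textbf{181} (2015), 993--1031.

\bibitem[Gro05]{Gro05} L.~K. Grover, \emph{Fixed-point quantum search}, Phys. Rev. Lett. \textbf{95} (2005), 150501.

\bibitem[LS26]{LS26} L.~Lai and J.~Sprang, \emph{On the $P(t)$-adic Littlewood conjecture in odd characteristics}, arXiv:2606.00633.

\bibitem[Lin06]{Lin06} E.~Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006), 165--219.

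\bibitem[Mah29]{Mah29} K.~Mahler, \emph{Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. \textbf{101} (1929), 342--366.

\bibitem[Mar00]{Mar00} G.~Margulis, \emph{Problems and conjectures in rigidity theory}, Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000, 161--174.

\bibitem[Mau10]{Mau10} F.~Maucourant, \emph{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann. of Math. \textbf{171} (2010), 557--570.

\bibitem[Moz95]{Moz95} S.~Mozes, \emph{Actions of Cartan subgroups}, Israel J. Math. \textbf{90} (1995), 253--294.

\bibitem[NC95]{NC95} F.~Nijhoff and H.~Capel, \emph{The discrete Korteweg--de Vries equation}, Acta Appl. Math. \textbf{39} (1995), 133--158.

\bibitem[Nis96]{Nis96} K.~Nishioka, \emph{Mahler functions and transcendence}, Lecture Notes in Math. 1631, Springer, 1996.

\bibitem[Sha11]{Sha11} U.~Shapira, \emph{A solution to a problem of Cassels and Diophantine properties of cubic numbers}, Ann. of Math. \textbf{173} (2011), 543--557.

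\bibitem[Sze22]{Sze22} G.~Szeg\H{o}, \emph{\"Uber Potenzreihen mit endlich vielen verschiedenen Koeffizienten}, Sitzungsber. Preuss. Akad. Wiss. (1922), 88--91.

\bibitem[Tom13]{Tom13} G.~Tomanov, \emph{Locally divergent orbits on Hilbert modular spaces}, Int. Math. Res. Not. (2013), 1404--1433.

\end{thebibliography}

\end{document}
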